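\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\bEmb}{\overline{\mathrm{Emb}}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\HGC}{\mathrm{HGC}}
\newcommand{\MC}{\mathrm{MC}_\bullet}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Disk}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cut}{/\!\!/}
\DeclareMathOperator*{\hocolim}{hocolim}
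\DeclareMathOperator*{\holim}{holim}

\title[Rational homotopy theory of embedding spaces]{Rational homotopy theory of embedding spaces through graphs in the target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct graph complex models for spaces of embeddings modulo immersions in codimension at least three, for oriented targets with arbitrary fundamental group and tangent bundle. For a target $X\times\RR^2$ the model is explicit and depends only on homotopy data. For a general target it is a filtered deformation of the explicit model.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact smooth $m$-manifold and let $N$ be an oriented smooth $n$-manifold without boundary, with $1\le m\le n-3$. Embedding calculus \cite{Weiss,GW,GK} identifies $\Emb(M,N)$ with a derived mapping space between operadic right modules, formed by the framed configuration spaces of $M$ and of $N$. The rational homotopy theory of operadic modules of Willwacher \cite{W} is aimed at modules of this kind. The space of immersions is a space of sections, so the part that one wants to compute is the homotopy fiber
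\[
\bEmb(M,N)=\mathrm{hofib}_f\big(\Emb(M,N)\to\Imm(M,N)\big).
\]

For $N=\RR^n$ this has been achieved to a large extent. After work of Arone, Lambrechts and Voli\'c \cite{ALV} and of Arone and Turchin \cite{AT}, the rational homotopy type was expressed through hairy graphs by Fresse, Turchin and Willwacher \cite{FTW1,FTW2}. Abramyan \cite{Ab1} obtained graph complexes for parallelized manifolds, using the models of \cite{W2}. For other targets there are two difficulties. First, the known models of framed configuration spaces \cite{CDIW} have not led to a description of embedding spaces, see \cite{Ab2}. Second, Sullivan models of the configuration spaces of $N$ need not determine their rational homotopy groups when $\pi_1N\neq1$. For infinite $\pi_1N$ the computations known to us concern the first few layers of the Taylor tower, see for example \cite{Dax,BG,Kos}.

This paper avoids both difficulties by using graphs that are mapped to the target. To any continuous map $f\colon S\to Y$ we attach an $L_\infty$-algebra
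\[
\HGC_n(f)=\bigoplus_{\Gamma}\Big(\Omega\big(S^{H};\,C_*(\Map_H(\Gamma,Y))\big)\otimes{\det}_n\Gamma\Big)^{\mathrm{Aut}\,\Gamma}.
\]
The sum is over connected hairy graphs, $H$ is the set of ends of the hairs of $\Gamma$, and $\Map_H(\Gamma,Y)$ is the space of maps whose values on $H$ are prescribed by $f$. The operations split vertices and join hairs. They preserve the \emph{weight}, which is the number of edges minus the number of internal vertices. The definition is given in section \ref{sec:graphs}. For $Y$ a point it is, up to quasi-isomorphism, that of \cite{FTW2}.

Call a map of spaces a \emph{componentwise rationalization} if each component of the source is nilpotent and is mapped by a rationalization to a component of the target. We write $\MC$ for the Maurer--Cartan space of the completion by weight.

\begin{introthm}\label{thm:split}
Let $N=X\times\RR^2$, where $X$ is any oriented manifold, and let $f$ be any immersion of $M$ in $X=X\times\{0\}$.
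\begin{itemize}
\item There is a componentwise rationalization
\[
\bEmb(M,X\times\RR^2)\longrightarrow\MC(\HGC_n(f)).
\]
\item Its restriction to $\bEmb(M,X)$ is homotopic to the constant map $0$. In particular, if $f$ is an embedding, then for all $i\geq1$
\[
\pi_i\big(\bEmb(M,X\times\RR^2),f\big)\otimes\QQ\cong H_i(\HGC_n(f)).
\]
\end{itemize}
\end{introthm}

Here and below $\pi_1\otimes\QQ$ means the Malcev Lie algebra. The hypothesis on $f$ holds for every immersion in $N$, up to regular homotopy, if $2m+2\le n$. So the theorem covers, for example, all knots in four-dimensional oriented $1$-handlebodies.

\begin{introthm}\label{thm:general}
Let $N$ be any oriented manifold and let $f\colon M\to N$ be an embedding.
\begin{itemize}
\item The completion of $\HGC_n(f)$ carries an $L_\infty$-structure $\ell'$, whose operations differ from the standard ones by terms that strictly raise the weight, and there is a componentwise rationalization
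\[
\bEmb(M,N)\longrightarrow\MC(\HGC_n(f),\ell')
\]
that sends $f$ to $0$.
\item There is a spectral sequence, with differentials $d^r\colon E^r_{w,i}\to E^r_{w+r,i-1}$,
\[
E^1_{w,i}=H_i(\HGC^w_n(f))\ \Longrightarrow\ \pi_i\big(\bEmb(M,N),f\big)\otimes\QQ\qquad(i\ge1).
\]
Here $w\geq1$ is the weight, and $E^1_{w,i}=0$ for $i\le w(n-m-2)-m$.
\end{itemize}
\end{introthm}

The algebra $\HGC_n(f)$ sees only the number $n$ and the rational homotopy type of $f$ over the fundamental group of the target (Corollary \ref{cor:invariance}). Both theorems also have versions for long embeddings. For aspherical $X$ the result is purely combinatorial.

\begin{introcor}\label{cor:beads}
Let $X$ be a connected oriented aspherical manifold with nonempty boundary, of dimension $n-2>m\geq1$. Take as base point a standard disk $D^m$ in a half-ball at the boundary of $X$. Then for $i\geq1$ the group $\pi_i\bEmb_\partial(D^m,X\times\RR^2)\otimes\QQ$ is the $i$-th homology of the complex spanned by pairs
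\[
\big(\Gamma,\ \rho\colon\pi_1(\Gamma/H)\to\pi_1X\big),
\]
with $\Gamma$ a connected hairy graph and with the differential that splits internal vertices. Edges have degree $n-1$, internal vertices have degree $-n$, and ends of hairs have degree $-m$.
\end{introcor}

This includes, in all degrees, the arcs in $S^1\times B^{n-1}$ studied by Budney and Gabai \cite{BG}.

Some things are not done here. The correction terms in Theorem \ref{thm:general} are shown to exist, but we do not compute them. They can be nonzero, see section \ref{sec:example}. We make no claim about the induced maps on $\pi_0$, and we do not compute the connecting homomorphism from the homotopy groups of $\Imm(M,N)$.

\subsection*{Sketch of the construction}
Embedding calculus cuts the source into disks. We cut the target into disks as well. Both $\bEmb(U,N)$, for $U$ a union of disks, and the Chevalley--Eilenberg coalgebra of the graph complex turn out to be homotopy colimits of local pieces. On either side the local pieces have the cohomology of products of configuration spaces of $\RR^n$. Once they are graded by weight, each weight lies in a single degree. They then belong to an ordinary category, and all questions of coherence, including those about tangent bundles, reduce to a computation in cohomology. In general the grading appears on the associated graded of the Whitehead filtration. For $X\times\CC$ it exists from the start, by the formality of graphic arrangements in the factor $\CC$.

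Several ingredients have a history. The idea of obtaining weights from a factor $\RR^2$ is due to Boavida de Brito and Horel \cite{BH}, building on \cite{BW}. Resolving configuration spaces by disks in the target is standard in factorization homology \cite[section 5.5]{HA}. Graphs labeled by a fundamental group appear in \cite{GL,Wat}. A stable precursor of our homotopy invariance statement is Arone's description of the orthogonal derivatives of $V\mapsto\Sigma^\infty\bEmb(M,N\times V)$ \cite{Ar}.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the results that we cite. Section \ref{sec:graphs} introduces the graph complexes. Section \ref{sec:disks} treats embeddings of unions of disks, and section \ref{sec:proofs} deduces Theorems \ref{thm:split} and \ref{thm:general}. Section \ref{sec:special} contains the version for long embeddings and the corollaries.

\section{Preliminaries}\label{sec:prelim}

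\subsection{Notation}
We work over $\QQ$ with homological degrees, and $C_*$ denotes singular chains. Diagrams, natural maps and coalgebras are understood in the $\infty$-categorical sense unless they are given by strict formulas. Coalgebras are counital and cocommutative. Their colimits are computed on underlying objects.

Our $L_\infty$-algebras are shifted: all operations $\ell_k$ are symmetric of degree $-1$. The Chevalley--Eilenberg coalgebra $\CE(\fg)$ is $\mathrm{Sym}(\fg)$ with the corresponding differential.

We let $\Imm(U,N)$ be the space of fiberwise injective bundle maps $TU\to TN$. In positive codimension it is weakly equivalent to the space of immersions, by the Smale--Hirsch theorem.

\subsection{Graded and filtered objects}\label{sec:filtered}
A graded complex is a family $(V^w)_{w\ge0}$, and a filtered complex is a sequence $\Fil^0\leftarrow\Fil^1\leftarrow\cdots$. We call $w$ the weight. A filtered complex is complete if $\holim_w\Fil^w\simeq0$. The functors $\Fil^0$ and $\gr$ are symmetric monoidal and preserve limits and colimits. Graded and filtered $L_\infty$-algebras are always assumed to be concentrated in weights $\geq1$.

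Call a graded complex \emph{pure} if $V^w$ has homology only in degree $w(n-1)$. Mapping spaces between pure objects are discrete, and tensor products of pure objects are pure. So homology is a symmetric monoidal equivalence from pure objects to an ordinary category of graded vector spaces. Hence:
\begin{itemize}
\item[(P)] Two diagrams of pure graded coalgebras are equivalent as soon as their homology coalgebras are naturally isomorphic.
\end{itemize}

Suppose that the homology of a complex $V$ lies in degrees $0,n-1,2(n-1),\dots$. Its \emph{Whitehead filtration} is given by the connective covers $\Fil^wV=\tau_{\geq w(n-1)}V$. By the K\"unneth theorem this is a symmetric monoidal functor on such complexes, so it preserves coalgebras. Its associated graded is pure.

We use Koszul duality in the following form \cite[Propositions 4.1.2 and 4.3.3]{FG}. It applies because graded complexes and complete filtered complexes in weights $\ge1$ form pro-nilpotent categories.
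\begin{itemize}
\item[(K)] The functor $\CE$ is an equivalence from graded $L_\infty$-algebras to coaugmented graded coalgebras with weight zero part $\QQ$. The same holds for complete filtered objects, with $\CE$ completed. The two equivalences commute with $\gr$.
\end{itemize}
A graded coalgebra with weight zero part $\QQ$ has a contractible space of coaugmentations.

\subsection{Recollection of rational homotopy theory}
For a complete filtered $L_\infty$-algebra $\fg$, the space $\MC(\fg)$ consists of the Maurer--Cartan elements of $\fg\hat\otimes\Omega(\Delta^\bullet)$. It is the limit of a natural tower of principal fibrations, classified by maps to the Eilenberg--MacLane spaces of the suspensions of the $\gr^w\fg$. So $\MC$ inverts maps that are quasi-isomorphisms on $\gr$, and it preserves homotopy limits. Moreover $\pi_i(\MC(\fg),0)=H_i(\fg)$ for $i\geq1$. See \cite{DR,Be}.

We call $\fg$ \emph{simply connected} if $\gr^w\fg$ has homology only in degrees $>w$. The theorems of Sullivan and Quillen are used as follows \cite{BoGu,Q,Hi}.
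\begin{itemize}
\item[(S)] If $Z$ is a simply connected rational space of finite type, then the space of maps $Y\to Z$ is equivalent to the space of maps of commutative algebras $C^*(Z)\to C^*(Y)$.
\item[(Q)] The functor $C_*$ from pointed simply connected rational spaces to coaugmented coalgebras is fully faithful. If $\fg$ is simply connected, then $\MC(\fg)$ is such a space, and $C_*\MC(\fg)\simeq\CE(\fg)$ naturally in $\fg$.
\end{itemize}
There is no finiteness assumption in (Q). For simply connected $\fg$, completing $\CE(\fg)$ does not change its homology.

\subsection{Recollection of embedding calculus}\label{sec:calculus}
Let $\Disk(M)$ be the poset of open subsets of the interior of $M$ that are diffeomorphic to a finite disjoint union of copies of $\RR^m$. Since $n-m\ge3$, the convergence theorem \cite{GW,GK} gives
\begin{equation}\label{equ:GKW}
\bEmb(M,N)\simeq\holim_{U\in\Disk(M)}F(U),\qquad F(U):=\bEmb(U,N).
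\end{equation}
Let $K=\pi_0U$ and choose a center in every disk $U_a$, $a\in K$. Shrinking the disks to their centers shows that $F(U)$ is the homotopy fiber of $\Conf_K(N)\to N^K$. In particular $F(U)$ is simply connected, and $F$ sends isotopy equivalences to weak equivalences.

We also need a covering criterion \cite[Theorem A.3.1]{HA}.
\begin{itemize}
\item[(C)] Let $i\mapsto Y_i$ be a functor from a poset to the open subsets of a space $Y$. If the subposet $\{i\mid y\in Y_i\}$ is weakly contractible for every $y\in Y$, then $\hocolim_iY_i\simeq Y$.
\end{itemize}
The elements of $\Disk(X)$ that contain a given finite set form a cofiltered poset. So for any manifolds $X$ and $E$ and any finite set $K$ we get
\begin{equation}\label{equ:cover}
\hocolim_{D\in\Disk(X)}D^K\simeq X^K,\qquad
\hocolim_{D\in\Disk(X)}\Conf_K(D\times E)\simeq\Conf_K(X\times E).
\end{equation}

\subsection{Graphic arrangements}
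For a simple graph $G$ with vertex set $K$, let $\Conf_G(Y)\subset Y^K$ consist of the tuples with $y_a\ne y_b$ for every edge $ab$ of $G$. The cohomology ring of $\Conf_G(\CC)$ is generated by the classes $d\log(z_a-z_b)$, so $H^k$ is pure of Hodge weight $2k$. We use a theorem of Cirici and Horel \cite{CH}.
\begin{itemize}
\item[(F)] On the category of complex varieties whose $H^k$ is pure of Hodge weight $2k$ for all $k$, the symmetric monoidal functors $C_*(-;\QQ)$ and $H_*(-;\QQ)$ are equivalent.
\end{itemize}
Every variety is a coalgebra through its diagonal. So these two functors are also equivalent as functors to coalgebras.

\section{Hairy graphs in a space}\label{sec:graphs}

\subsection{Definition}
A \emph{hairy graph} is a finite graph $\Gamma$, with loops and multiple edges allowed, all of whose vertices have valence $1$ or at least $3$. The univalent vertices are called \emph{ends} and form the set $H=H(\Gamma)$. The others are called \emph{internal}. We require every component to have an end.

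If $\Gamma$ has $e$ edges, $v$ internal vertices and $h$ ends, its weight is $w=e-v$. From $2e\ge3v+h$ we get $v\le2w-h$, so there are finitely many graphs of each weight. Let $\det_n\Gamma$ be the tensor product of a line of degree $n-1$ for each edge and a line of degree $-n$ for each internal vertex. Reversing an edge acts on it by $(-1)^n$.

An edge $\epsilon$ is \emph{contractible} if it is not a loop and has an internal endpoint. We then define a hairy graph $\Gamma\cut\epsilon$ of the same weight.
\begin{itemize}
\item If both endpoints are internal, we contract $\epsilon$.
\item If $\epsilon$ joins an end $x$ to an internal vertex $y$, we remove $x$, $\epsilon$ and $y$, and give every remaining half-edge at $y$ a new end of its own.
\end{itemize}
In both cases there is a map $\Gamma\cut\epsilon\to\Gamma/\epsilon$, which sends the new ends to $x$. Removing the lines of $\epsilon$ and of an internal endpoint, with $\epsilon$ directed towards that endpoint, gives an isomorphism $\det_n(\Gamma\cut\epsilon)\to\det_n\Gamma$ of degree $-1$.

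Now let $f\colon S\to Y$ be continuous and let $\Gamma$ be connected. For a singular simplex $\sigma\colon\Delta^q\to S^H$, let $L_\sigma(\Gamma)$ be the space of maps $\Delta^q\times\Gamma\to Y$ that are given by $f\sigma$ on $\Delta^q\times H$. It is contravariant in $\sigma$ and is equivalent to a fiber $\Map_H(\Gamma,Y)$ of the fibration $\Map(\Gamma,Y)\to Y^H$. Put
\[
A(\Gamma)=\Omega\big(S^H;C_*(\Map_H(\Gamma,Y))\big):=\holim_\sigma C_*(L_\sigma(\Gamma)).
\]
For the homotopy limit we take the Thom--Sullivan model, that is, polynomial forms on the nerve of the index category with values in the diagram. This model and the functor $C_*$ are strictly lax symmetric monoidal. For a disconnected graph we let $A(\Gamma)$ be the tensor product over its components.

A contractible edge gives a chain map
\[
\epsilon_*\colon A(\Gamma\cut\epsilon)\to A(\Gamma).
\]
For connected $\Gamma$ it is defined as follows. Multiply the tensor factors and restrict along the diagonal $S^{H(\Gamma)}\to S^{H(\Gamma\cut\epsilon)}$. Over this diagonal the maps $\Gamma\cut\epsilon\to Y$ descend to $\Gamma/\epsilon$, and we compose them with the collapse $\Gamma\to\Gamma/\epsilon$. For disconnected $\Gamma$ we act on the component that contains $\epsilon$.

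Let $\HGC_n(f)$ be the space of finitely supported functions $\alpha$ that assign to every connected hairy graph an element $\alpha(\Gamma)\in A(\Gamma)\otimes\det_n\Gamma$, invariantly under isomorphisms. The coalgebra $\mathrm{Sym}(\HGC_n(f))$ is the space of such functions on all hairy graphs, with the coproduct dual to disjoint union. On it we put
\begin{equation}\label{equ:differential}
(d\alpha)(\Gamma)=d_A\,\alpha(\Gamma)+\sum_{\epsilon\text{ contractible}}\epsilon_*\,\alpha(\Gamma\cut\epsilon).
\end{equation}

\begin{prop}\label{prop:HGC}
The operator \eqref{equ:differential} makes $\HGC_n(f)$ an $L_\infty$-algebra graded by weight, with the following properties.
\begin{enumerate}
\item It is strictly contravariant in $S$ and covariant in $Y$. Weak equivalences in either variable induce quasi-isomorphisms.
\item For $S=M$ the map $\HGC_n(f)\to\holim_{U\in\Disk(M)}\HGC_n(f|_U)$ is an equivalence in each weight.
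\item For $S=M$ the homology in weight $w$ vanishes in degrees $\le w(n-m-2)-m$. If the components of $S$ are contractible, then $\HGC_n(f)$ is simply connected.
\end{enumerate}
\end{prop}

\begin{proof}
The operator $d$ is a coderivation, since it acts on one component of $\Gamma$ at a time. The terms of $d^2$ that do not involve $d_A$ are indexed by ordered pairs of edges which form a forest with at most one end in each component. The two orders give the same graph. They also give the same map on $A$, namely restriction to one diagonal followed by composition with the collapse of both edges. They give opposite maps on $\det_n$, because each step removes a line of odd degree. So $d^2=0$.

Property (1) is clear from the definition. Property (2) may be checked on each $A(\Gamma)$, as there are finitely many graphs of each weight. There it follows from \eqref{equ:cover}, because cochains with coefficients in a local system take homotopy colimits to homotopy limits.

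For (3), the line $\det_n\Gamma$ has degree $(n-1)w-v\ge(n-3)w+h$. For $S=M$ the homology of $A(\Gamma)$ lies in degrees $\ge-mh$. A connected graph has $h\le w+1$, so the total degree is at least
\[
(n-3)w-(m-1)(w+1)=w(n-m-2)-m+1.
\]
If the components of $S$ are contractible, then the homology of $A(\Gamma)$ lies in degrees $\ge0$, and $(n-3)w+h>w$ since $n\geq4$.
\end{proof}

\subsection{Graphs with coefficients}\label{sec:Kgraphs}
Let $K$ be a finite set. A \emph{$K$-graph} is obtained from a hairy graph and a labeling $H\to K$ by gluing every end to its label. So it has external vertices $K$ of arbitrary valence and internal vertices of valence $\ge3$, and every component meets $K$. On $K$-graphs the operation $\Gamma\cut\epsilon$ becomes the contraction $\Gamma/\epsilon$.

A \emph{coefficient system} $V$ assigns a complex to each $K$-graph, naturally for isomorphisms. It also assigns a quasi-isomorphism $\epsilon_*\colon V(\Gamma/\epsilon)\to V(\Gamma)$ to each contractible edge, and the composite for two successive contractions must not depend on their order. Formula \eqref{equ:differential} then defines a complex $\mathsf G_K(V)$.

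Suppose that $S$ has contractible components, indexed by $K$. Then $A(\Gamma)$ splits according to the labelings of the ends, and we obtain
\begin{equation}\label{equ:CE}
\CE(\HGC_n(f))=\mathsf G_K(V_f),\qquad V_f(\Gamma)\simeq C_*(\Map_K(\Gamma,Y)).
\end{equation}
This $V_f$ is a coefficient system because $\Gamma\to\Gamma/\epsilon$ is a homotopy equivalence relative to $K$.

The next lemma extends the argument of Kontsevich and Lambrechts--Voli\'c \cite{K,LV} from constant to arbitrary coefficients.

\begin{lemm}\label{lem:forest}
If $V(\Gamma)$ is acyclic for every forest $\Gamma$ without internal vertices, then $\mathsf G_K(V)$ is acyclic.
\end{lemm}

\begin{proof}
We use induction on $|K|$. For $K=\emptyset$ there is only the empty graph. Otherwise choose $a\in K$ and sort the graphs into four types:
\begin{enumerate}
\item[(i)] $a$ is isolated;
\item[(ii)] $a$ is univalent and joined to an external vertex $b$;
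\item[(iii)] $a$ is univalent and joined to an internal vertex;
\item[(iv)] $a$ has valence at least two.
\end{enumerate}
Contractions preserve types (i) and (ii). So the functions supported on types (iii) and (iv) form a subcomplex.

Contracting the edge $\epsilon_a$ at $a$ is an equivalence from the groupoid of graphs of type (iii) to that of graphs of type (iv). Filter the subcomplex by the number of internal vertices, not counting the neighbor of $a$ in type (iii). The filtration is finite in each weight. Its associated graded is a sum of invariants, under finite groups, of the cones of the maps $(\epsilon_a)_*$. So the subcomplex is acyclic.

Up to shifts, the quotient is a sum of complexes $\mathsf G_{K\setminus a}(V')$. Here $V'(\Gamma)$ is the value of $V$ on the graph obtained by adding to $\Gamma$ either the isolated vertex $a$ or an edge $ab$, with $b$ fixed. These complexes are acyclic by induction.
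\end{proof}

Consider also the constant system $\QQ$. The dual of $\mathsf G_K(\QQ)$ is a commutative algebra, in which the edge $ab$ defines a class $\omega_{ab}=(-1)^n\omega_{ba}$ of weight $1$. Order $K$. The same induction shows that the products of classes $\omega_{ab}$ with $b<a$, in which each $a$ occurs at most once as first index, form a basis of the cohomology. In particular $\omega_{aa}=0$ and $\omega_{ab}^2=0$, by the cases $|K|\leq2$. The tripod gives the Arnold relation. We recover the result of \cite{K,LV}:
\begin{equation}\label{equ:arnold}
H^*(\mathsf G_K(\QQ))\cong H^*(\Conf_K(\RR^n)),\qquad\omega_{ab}\mapsto\omega_{ab}.
\end{equation}

\section{Rational homotopy theory of embeddings of disks}\label{sec:disks}

To treat both theorems together, write $N=X\times E$ with $E=\RR^0$ or $E=\CC$, and let $f\in\Imm(M,X)$. For $U\in\Disk(M)$ put
\[
\fh(U)=\HGC_n(f\colon U\to X).
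\]
In this section we compare the presheaves $F$ and $\fh$.

\subsection{Cutting the target into disks}
We define an ordinary category $\cT$. Its objects are triples $t=(U,D,p)$ with $U\in\Disk(M)$, $D\in\Disk(X)$ and
\[
p\colon\Delta^{q+1}\to\Imm(U,X).
\]
We require that $p$ sends the last vertex to $f|_U$, and that its restriction $p_0$ to the opposite face $\Delta^q$ has values in $\Imm(U,D)$. A morphism $(U,D,p)\to(U',D',p')$ consists of inclusions $U'\subset U$ and $D\subset D'$ and a monotone map $[q']\to[q]$, such that $p'$ is the resulting restriction of $p$.

For fixed $U$ and $D$, the maps $p$ are the simplices of the homotopy fiber of $\Imm(U,D)\to\Imm(U,X)$. By evaluation at the centers, this is the homotopy fiber of $D^K\to X^K$, where $K=\pi_0U$. The projection $\cT\to\Disk(M)^{op}$ is an opfibration. So homotopy colimits over its fibers $\cT(U)$ are functorial in $U$. Each $\cT(U)$ is weakly contractible by \eqref{equ:cover}, since homotopy colimits commute with homotopy fibers over a fixed base.

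Let $D\subset X$ be open and let $r\colon Z\to\Imm(U,D)$ be a map. We attach two objects to $r$:
\begin{align*}
\Phi(r,D)&=\mathrm{hofib}_r\big(\Map(Z,\Emb(U,D\times E))\to\Map(Z,\Imm(U,D\times E))\big),\\
\fh(r,D)&=\HGC_n(r\colon Z\times U\to D).
\end{align*}
Both are strictly contravariant in $Z$ and $U$ and covariant in $D$. So we obtain functors $\Phi(t)=\Phi(p_0,D)$ and $\fh(t)=\fh(p_0,D)$ on $\cT$. The natural zigzag
\begin{equation}\label{equ:zigzag}
\Phi(p_0,D)\to\Phi(p_0,X)\xleftarrow{\ \sim\ }\Phi(p,X)\xrightarrow{\ \sim\ }\Phi(f|_U,X)=F(U)
\end{equation}
and its analogue for $\fh$ give natural maps $\Phi(t)\to F(U)$ and $\fh(t)\to\fh(U)$.

\begin{prop}\label{prop:descent}
These maps induce equivalences, natural in $U$,
\[
\hocolim_{t\in\cT(U)}\Phi(t)\simeq F(U),\qquad
\hocolim_{t\in\cT(U)}\CE(\fh(t))\simeq\CE(\fh(U)).
\]
The first is an equivalence of spaces and the second of graded coalgebras.
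\end{prop}

\begin{proof}
Fix $U$ and its centers. The space $\Phi(t)$ is the homotopy fiber of $\Conf_K(D\times E)\to D^K$ over $p_0$. The homotopy colimit over $p$ is therefore the homotopy fiber of $\Conf_K(D\times E)\to X^K$ over $f$. By \eqref{equ:cover}, the homotopy colimit over $D$ of these spaces is $F(U)$.

The second statement can be checked on underlying complexes. Since $\cT(U)$ is weakly contractible, the last two arrows of \eqref{equ:zigzag} identify the target with $\hocolim_t\CE(\fh(p_0,X))$. By \eqref{equ:CE}, the cone of our map is then $\mathsf G_K(V)$ for a coefficient system $V$ with
\[
V(\Gamma)\simeq\mathrm{cone}\Big(\hocolim_{t\in\cT(U)}C_*(\Map_K(\Gamma,D))\to C_*(\Map_K(\Gamma,X))\Big).
\]
If $\Gamma$ is a forest, then $\Map_K(\Gamma,D)$ is the homotopy fiber of the diagonal $D^{\pi_0\Gamma}\to D^K$ over $p_0$. The homotopy colimit over $p$ is the homotopy fiber of $D^{\pi_0\Gamma}\to X^K$. By \eqref{equ:cover}, the homotopy colimit over $D$ is the homotopy fiber of $X^{\pi_0\Gamma}\to X^K$, which is $\Map_K(\Gamma,X)$. So $V(\Gamma)$ is acyclic, and Lemma \ref{lem:forest} applies.
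\end{proof}

For a graph with cycles, $V(\Gamma)$ is in general far from acyclic. Descent holds for the graph complex as a whole, and not graph by graph.

\begin{prop}\label{prop:local}
The spaces $\Phi(t)$ are simply connected, of finite type, and have homology only in degrees divisible by $n-1$. The graded coalgebras $\CE(\fh(t))$ are pure. There is an isomorphism of coalgebras, natural in $t\in\cT$,
\[
H_*(\Phi(t))\cong H_*(\CE(\fh(t))).
\]
\end{prop}

\begin{proof}
Let $g\colon K\to J=\pi_0D$ be the map induced by $p_0$. Then
\[
\Phi(t)\simeq\prod_{j\in J}\Conf_{g^{-1}(j)}(D_j\times E),
\]
and each $D_j\times E$ is an oriented copy of $\RR^n$. On the other side, $\Map_K(\Gamma,D)$ is contractible if $g$ is constant on the external vertices of each component of $\Gamma$, and it is empty otherwise. Hence
\[
\CE(\fh(t))\simeq\bigotimes_{j\in J}\mathsf G_{g^{-1}(j)}(\QQ).
\]
By \eqref{equ:arnold} the two cohomology rings have the same presentation. The generators are the $\omega_{ab}$ with $a\ne b$ and $g(a)=g(b)$. On the side of $\Phi$ their signs are fixed by the orientation of $N$.

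It remains to check naturality on generators. Let $t\to t'$ be a morphism, and suppose that the disks $a',b'$ of $U'$ lie in the disks $a,b$ of $U$. If $a\neq b$ and $g(a)=g(b)$, then $\omega_{a'b'}$ pulls back to $\omega_{ab}$. For graphs this is the definition of restriction. For $\Phi$ it holds because an orientation preserving embedding $\RR^n\to\RR^n$ has degree one on $\Conf_2(\RR^n)$. In the remaining cases the pullback factors through the object $(U_a\cup U_b,D,p)$. On both sides this object has the cohomology of a point, so the pullback is zero.
\end{proof}

\subsection{General targets}
Take $E=\RR^0$ and suppose that $f$ is an embedding. Then $F$ is a presheaf of pointed spaces.

\begin{prop}\label{prop:filtered}
There is a presheaf $\fg$ of complete filtered $L_\infty$-algebras on $\Disk(M)$, with natural equivalences $\gr\,\fg(U)\simeq\fh(U)$ and $F(U)_\QQ\simeq\MC(\fg(U))$. The latter preserves base points.
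\end{prop}

\begin{proof}
Give $C_*\Phi(t)$ its Whitehead filtration, and form the filtered coalgebra
\[
\mathbf C(U)=\hocolim_{t\in\cT(U)}C_*\Phi(t).
\]
It is complete, because $\Fil^w\mathbf C(U)$ has homology in degrees $\ge w(n-1)$. By Proposition \ref{prop:descent} we have $\Fil^0\mathbf C(U)\simeq C_*F(U)$.

By Proposition \ref{prop:local} and (P), the functors $\gr\,C_*\Phi$ and $\CE(\fh)$ from $\cT$ to graded coalgebras are equivalent. So Proposition \ref{prop:descent} also gives $\gr\,\mathbf C(U)\simeq\CE(\fh(U))$, naturally in $U$.

The base point gives a natural coalgebra map $\QQ\to\Fil^0\mathbf C(U)$. The functor that places a complex in filtration zero is left adjoint to $\Fil^0$, and this adjunction is symmetric monoidal. So we obtain a natural coaugmentation of the filtered coalgebra $\mathbf C(U)$. Now (K) provides $\fg(U)$ with $\CE(\fg(U))\simeq\mathbf C(U)$ and $\gr\,\fg(U)\simeq\fh(U)$. It is simply connected by Proposition \ref{prop:HGC}(3). Thus $C_*\MC(\fg(U))\simeq C_*F(U)$ as presheaves of coaugmented coalgebras, and we conclude by (Q).
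\end{proof}

\subsection{Split targets}
Now take $E=\CC$, and let $f\in\Imm(M,X)$ be arbitrary. Write $\Phi_\emptyset(t)$ for the space defined like $\Phi(t)$, but with $D$ in place of $D\times\CC$.

\begin{lemm}\label{lem:weights}
The functor $C_*\Phi$ from $\cT$ to coalgebras lifts to pure graded coalgebras. The map $C_*\Phi_\emptyset\to C_*\Phi$ lifts to a graded map with source in weight zero.
\end{lemm}

\begin{proof}
Let $\mathcal P(K)$ be the poset of pairs $G\subset G'$ of simple graphs on $K$, ordered by increasing $G$ and decreasing $G'$. Write $G^c$ for the complementary graph. The open subsets
\[
\Conf_{G^c}(D)\times\Conf_{G'}(\CC)\subset\Conf_K(D\times\CC)
\]
form a functor on $\mathcal P(K)$. Let $(x,z)$ be a point of the right-hand side. Let $G_x$ consist of the pairs with $x_a=x_b$, and $G^z$ of the pairs with $z_a\ne z_b$. Then $G_x\subset G^z$. The point lies in the subset indexed by $(G,G')$ exactly if $G_x\subset G\subset G'\subset G^z$. These indices have a least element. So by (C)
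\begin{equation}\label{equ:product}
\hocolim_{(G,G')\in\mathcal P(K)}\Conf_{G^c}(D)\times\Conf_{G'}(\CC)\simeq\Conf_K(D\times\CC).
\end{equation}

We next make this decomposition natural on $\cT$. Let $\Emb_G(U,D)$ be the space of smooth maps $U\to D$ that embed every disk, and for which $U_a$ and $U_b$ have disjoint images whenever $ab$ is an edge of $G^c$. Define $\Phi_G(t)$ like $\Phi_\emptyset(t)$, with $\Emb_G(U,D)$ in place of $\Emb(U,D)$. Placing the disk $U_a$ at height $z_a\in\CC$ gives a map
\[
\Emb_G(U,D)\times\Conf_{G'}(\CC)\to\Emb(U,D\times\CC).
\]
Together with the linear path from $z$ to $0$, it gives $\Phi_G(t)\times\Conf_{G'}(\CC)\to\Phi(t)$.

An inclusion $U'\subset U$ induces $\phi\colon K'\to K$. Let $\phi^*G$ consist of the pairs that $\phi$ maps to edges of $G$. In particular, two disks inside the same disk of $U$ are never joined in $\phi^*G$. We have restriction maps
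\[
\Emb_G(U,D)\to\Emb_{\phi^*G}(U',D),\qquad
\Conf_{G'}(\CC)\to\Conf_{\phi^*G'}(\CC),\quad z\mapsto z\circ\phi,
\]
and the second one is a morphism of varieties. So we obtain a map
\[
\hocolim_{(G,G')\in\mathcal P(K)}\Phi_G(t)\times\Conf_{G'}(\CC)\to\Phi(t)
\]
that is natural in $t$. By shrinking the disks, $\Phi_G(t)$ is the homotopy fiber of $\Conf_{G^c}(D)\to D^K$. So the map is an equivalence by \eqref{equ:product}.

By (F) we now have a natural equivalence of coalgebras
\[
C_*\Phi(t)\simeq\hocolim_{(G,G')\in\mathcal P(K)}C_*\Phi_G(t)\otimes H_*(\Conf_{G'}(\CC)).
\]
Give the first factor weight $0$, and give $H_w$ weight $w$. This is the graded lift. The map from $C_*\Phi_\emptyset$ is the inclusion of the term $G=G'=\emptyset$, which has weight zero.

It remains to prove purity. The weight grading on $H^*(\Phi(t))$ is multiplicative and natural in $t$. So it suffices to show that $\omega_{ab}$ has weight one when $K=\{a,b\}$. In this case only the weights $0$ and $1$ occur. The part of weight zero is the homotopy pushout of
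\[
C_*\Phi_\emptyset(t)\xleftarrow{\ =\ }C_*\Phi_\emptyset(t)\longrightarrow C_*\Phi_{\{ab\}}(t)\simeq\QQ,
\]
which is $\QQ$. So $\omega_{ab}$ has weight one.
\end{proof}

\begin{prop}\label{prop:split}
For $E=\CC$ there is a rationalization $F(U)\to\MC(\fh(U))$, natural in $U$. Its restriction to $\bEmb(U,X)$ is naturally homotopic to the constant map $0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:weights}, Proposition \ref{prop:local} and (P), we have $C_*\Phi\simeq\CE(\fh)$ as functors from $\cT$ to graded coalgebras. By (Q) the right-hand side is $C_*\MC(\fh)$. The spaces $\MC(\fh(t))$ are simply connected, rational and of finite type. So (S) gives rationalizations $\Phi(t)\to\MC(\fh(t))$, natural in $t$. Consider the composite
\[
F(U)\simeq\hocolim_{\cT(U)}\Phi\longrightarrow\hocolim_{\cT(U)}\MC(\fh)\longrightarrow\MC(\fh(U)).
\]
The first arrow is a rational homology isomorphism. So is the second, by (Q) and Proposition \ref{prop:descent}. Both ends are simply connected and the right end is rational. Hence the composite is a rationalization.

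The graded map $C_*\Phi_\emptyset\to\CE(\fh)$ has its source in weight zero, so it factors naturally through the coaugmentation. By (S), the map $\Phi_\emptyset\to\MC(\fh)$ is naturally homotopic to $0$. Finally $\hocolim_{\cT(U)}\Phi_\emptyset\simeq\bEmb(U,X)$, by the proof of the first part of Proposition \ref{prop:descent}.
\end{proof}

\section{Rational homotopy theory of embedding spaces}\label{sec:proofs}

It remains to exchange rationalization with the homotopy limit \eqref{equ:GKW}. The argument is the usual one, compare \cite{FTW1,FTW2}. It needs no finiteness of homotopy groups.

\begin{lemm}\label{lem:rationalization}
The map $\holim_{\Disk(M)}F\to\holim_{\Disk(M)}F_\QQ$ is a componentwise rationalization.
\end{lemm}

\begin{proof}
Choose a point of the source, and use it to regard $F$ as a presheaf of pointed spaces. For an isotopy invariant pointed presheaf $G$, let $T_kG$ be its homotopy limit over the $U$ with at most $k$ disks. Then $\holim G=\holim_kT_kG$.

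By \cite[sections 8 and 9]{Weiss}, the fiber of $T_kG\to T_{k-1}G$ is a space of sections over the unordered configurations of $k$ points in $M$, trivial near the fat diagonal. The sections take values in the total homotopy fiber of the $k$-cube obtained from $G$ by forgetting disks. As $M$ is compact, this is a space of sections over a finite CW pair of dimension at most $km$.

Consider the cubes for $F$. The fiber of an edge is the homotopy fiber of the inclusion into $N$ of the complement of a finite set, so it is $(n-2)$-connected. For $j\ge2$ the total fiber of a $j$-dimensional face is $(j-1)(n-2)$-connected, by the standard estimate for configuration spaces \cite{GW}. All these fibers are simply connected. So their rationalizations are the corresponding fibers for $F_\QQ$. Thus for both $F$ and $F_\QQ$ the connectivity of the $k$-th layer is at least $(k-1)(n-2)-km$, which tends to infinity. It therefore suffices to treat $T_k$ for fixed $k$.

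By the description of the layers, $T_k$ lowers connectivity by at most $k(m+1)$. So we may replace $F$ by a Postnikov stage $P_qF$. Since the values of $F$ are simply connected, there are fiber sequences
\[
T_kP_qF\to T_kP_{q-1}F\to T_kK(\pi_qF,q+1).
\]
The last term is an infinite loop space. By the finiteness of the layers, its homotopy groups tensored with $\QQ$ are those of $T_kK(\pi_qF\otimes\QQ,q+1)$. The components of the fiber of a map between nilpotent spaces are nilpotent, and rationalization of nilpotent groups is exact. The claim follows by induction on $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
By \eqref{equ:GKW}, Lemma \ref{lem:rationalization} and Proposition \ref{prop:split}, there is a componentwise rationalization
\[
\bEmb(M,N)\to\holim_U\MC(\fh(U)).
\]
The functor $\MC$ preserves homotopy limits. So the target is $\MC(\HGC_n(f))$ by Proposition \ref{prop:HGC}(2). The restriction to $\bEmb(M,X)$ factors through $\holim_U\bEmb(U,X)$, where it is homotopic to $0$ by Proposition \ref{prop:split}.

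The homotopy groups at $0$ are the homology groups of the completion of $\HGC_n(f)$. By Proposition \ref{prop:HGC}(3), the completion does not change the homology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\fg=\holim_U\fg(U)$, with $\fg(U)$ as in Proposition \ref{prop:filtered}. This is a complete filtered $L_\infty$-algebra, and $\gr\,\fg\simeq\HGC_n(f)$ by Proposition \ref{prop:HGC}(2). As in the previous proof we get a componentwise rationalization $\bEmb(M,N)\to\MC(\fg)$, which sends $f$ to $0$. The spectral sequence is that of the filtered complex $\fg$. By Proposition \ref{prop:HGC}(3) only finitely many weights contribute to each degree, so it converges.

To obtain $\ell'$, represent $\fg$ by a strict complete filtered $L_\infty$-algebra and split the filtration as a filtration of graded vector spaces. Transfer the structure along a weight preserving contraction of $\gr\,\fg$ onto its homology. The result is filtered quasi-isomorphic to $\fg$, and its weight preserving part is a minimal model of $\HGC_n(f)$. There is a weight preserving $L_\infty$-isomorphism between $\HGC_n(f)$ and the product of this minimal model with an acyclic abelian algebra. Multiply the transferred algebra by the same acyclic factor, and transport its structure along this isomorphism. This defines $\ell'$.
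\end{proof}

\section{Generalizations and special cases}\label{sec:special}

\subsection{Homotopy invariance}
The manifold structures of $M$ and $X$ do not enter the definition of $\HGC_n(f)$. More precisely, we have the following.

\begin{cor}\label{cor:invariance}
Let $f\colon S\to Y$ be a map between spaces of the homotopy type of CW complexes, with $Y$ connected. The weight graded $L_\infty$-algebra $\HGC_n(f)$ is unchanged, up to quasi-isomorphism, by each of the following operations:
\begin{itemize}
\item a homotopy of $f$;
\item composition with a map $Y\to Y'$ of connected spaces that is an isomorphism on $\pi_1$ and on $\pi_i\otimes\QQ$ for $i\geq2$;
\item composition with a map $S'\to S$ that is a rational homology isomorphism on the coverings pulled back from the universal cover of $Y$.
\end{itemize}
The same therefore holds for the model in Theorem \ref{thm:split} and for the first page in Theorem \ref{thm:general}. Replacing $n$ by $n+2$ shifts the part of weight $w$ up by $2w$.
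\end{cor}

\begin{proof}
For a homotopy, apply Proposition \ref{prop:HGC}(1) to the two ends of the cylinder. For connected $\Gamma$ the space $\Map_H(\Gamma,Y)$ is equivalent to $(\Omega Y)^w$, so the second operation does not change its rational homology. This homology is a local system pulled back from $Y^H$. By the K\"unneth theorem the third operation does not change the cohomology of $S^H$ with such coefficients. Finally, $n$ enters only through $\det_n\Gamma$.
\end{proof}

In particular, let $M\subset X$ be any compact submanifold, of positive dimension and codimension, of an oriented manifold. The rational homotopy groups of $\bEmb(M,X\times\RR^k)$ for all $k\ge2$ are then regradings of the homology of two complexes, one for each parity of $k$.

\subsection{Long embeddings}
Now let $X$ have a boundary, where again $N=X\times E$. Assume that $f$ is a neat embedding near $\partial M$, and that $f(\partial M)$ lies in a finite disjoint union $B\subset\partial X$ of open disks. The last condition always holds for arcs. Define $\bEmb_\partial(M,N)$ using embeddings and bundle maps that agree with $f$ near $\partial M$. Define $\HGC_n(f,\partial M)\subset\HGC_n(f)$ using forms that vanish on the simplices of $M^H$ with some coordinate in $\partial M$.

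\begin{thm}\label{thm:long}
Theorems \ref{thm:split} and \ref{thm:general} hold for $\bEmb_\partial(M,N)$ and $\HGC_n(f,\partial M)$.
\end{thm}

\begin{proof}
Remove $\partial X\setminus B$ from $X$. Let $\Disk(M)$ now consist of the disjoint unions of an open collar of $\partial M$ with finitely many open disks, and define $\Disk(X)$ in the same way. Let $K$ be the set of disks of $U$, not counting the collar. The equivalence \eqref{equ:GKW} and the description of the layers remain valid, with sections that are also trivial near the boundary \cite[section 10]{Weiss}. So does \eqref{equ:cover}, by the same application of (C). Applying it to the products of copies of $U$ and $\partial M$ gives Proposition \ref{prop:HGC}(2) for relative forms.

For fixed $U$, forgetting the collar is an equivalence on $F$, on $\Phi$, on $\fh$ and on the spaces of maps $p$. For $\fh$ this holds because a collar has no cohomology relative to $\partial M$. So Proposition \ref{prop:descent} is unchanged.

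The components of $D$ are still contractible, with Euclidean interiors, because $B$ is a union of disks. So Proposition \ref{prop:local} only needs one more case of naturality, in which $a'$ or $b'$ lies in the collar of $U$. Then the pullback of $\omega_{a'b'}$ factors through an object with at most one disk, and it vanishes on both sides.

In Lemma \ref{lem:weights} we require the elements of $\Emb_G(U,D)$ to embed the collar disjointly from all disks, and we place the collar at height $0\in\CC$. A disk of $U'$ that lies in the collar of $U$ gets height $0$ and is an isolated vertex of $\phi^*G$ and $\phi^*G'$. The maps of arrangement complements are still algebraic. The rest of the proofs is as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:beads}]
By Theorem \ref{thm:long} we have to compute the homology of $\HGC_n(f,\partial D^m)$. We may replace $f$ by a constant map. Let $R$ be the nonunital commutative algebra of forms on $D^m$ relative to the boundary. External products give quasi-isomorphisms
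\[
R^{\otimes H}\otimes C_*\big(\Map_*(\Gamma/H,X)\big)\to A(\Gamma).
\]
They are compatible with the maps $\epsilon_*$, where on the left the joining of hairs uses the product of $R$. The algebra $R$ is connected by quasi-isomorphisms to a line in degree $-m$ with zero product. After this replacement only the splitting of internal vertices remains. Since $X$ is aspherical, the space $\Map_*(\Gamma/H,X)$ is naturally equivalent to the set $\mathrm{Hom}(\pi_1(\Gamma/H),\pi_1X)$.
\end{proof}

As a check, put $\pi=\pi_1X$ and consider weight one, where there are two graphs. The line contributes $\QQ[\pi]/(g-(-1)^{n+m}g^{-1})$ in degree $n-2m-1$. The loop with one hair contributes $\QQ[\pi]/(g-(-1)^ng^{-1})$ in degree $n-m-2$. For $m=1$ they add up to $\QQ[\pi]$ in degree $n-3$, in agreement with the Dax invariant \cite{Dax,Kos}.

\subsection{The correction terms can be nonzero}\label{sec:example}
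Let $M$ consist of two disks, without boundary condition, and let $N=S^n$. Then $\bEmb(M,N)$ is the homotopy fiber of $\Conf_2(S^n)\to S^n\times S^n$. This is $\Omega S^n$, whose total rational homotopy is finite dimensional. On the other hand, the homology of $\HGC_n(f)$ in weight one is a shift of $H_*(\Omega S^n)$, which is infinite dimensional. So the spectral sequence of Theorem \ref{thm:general} has infinitely many nonzero differentials, and the factor $\RR^2$ in Theorem \ref{thm:split} cannot be omitted.

\end{document}
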